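\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{mtheo}{Theorem}
\renewcommand{\themtheo}{\Alph{mtheo}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{claim}[teo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{notation}[teo]{Notation}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\eqdef}{\stackrel{\scriptscriptstyle\mathrm{def}}{=}}
\newcommand{\MB}{\mathbf{MB}}
\newcommand{\Minv}{\mathcal M_{\mathrm{inv}}}
\newcommand{\Merg}{\mathcal M_{\mathrm{erg}}}
\newcommand{\bR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
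\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}

\title[An entropy threshold for ergodic approximation]
{An entropy threshold for approximation by ergodic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider blender-minimal diffeomorphisms of class $C^r$, $r\ge2$, that preserve an orientation of their one-dimensional central bundle. For almost every such diffeomorphism, in the sense of prevalence, we determine the closure of the set of ergodic measures and the closures of the interior level sets of the central Lyapunov exponent. The answer is a single inequality between entropy and exponents. For instance, an invariant measure $\mu$ with mean central exponent zero is a limit of nonhyperbolic ergodic measures if and only if
\[
h(\mu)\ge\frac12\int|\chi^c(x)|\,d\mu(x).
\]
Thus Sigmund's theorem on the density of periodic measures fails for almost every diffeomorphism in this class, although we show that it holds $C^r$-generically. This gives a negative answer to a question of D\'iaz, Gelfert, and Santiago.
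\end{abstract}

\maketitle

\section{Introduction}

On a hyperbolic basic set, and more generally under specification, every invariant measure is a weak$^\ast$ limit of periodic measures. This is a theorem of Sigmund \cite{Sig70,Sig74}. Abdenur, Bonatti, and Crovisier \cite{ABC} extended it to isolated transitive sets of $C^1$-generic diffeomorphisms. Their argument is perturbative and does not say what happens outside a residual set, or in higher regularity. We study this problem in the following class of robustly transitive nonhyperbolic systems.

\begin{defi}
A diffeomorphism of a closed manifold $M$ is \emph{blender-minimal} if
\begin{enumerate}
\item it has a partially hyperbolic splitting $TM=E^{ss}\oplus E^c\oplus E^{uu}$ into nontrivial bundles, with $\dim E^c=1$;
\item all leaves of its strong foliations $\cF^{ss}$ and $\cF^{uu}$ are dense; and
\item it has a stable and an unstable blender-horseshoe \cite{BD}.
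\end{enumerate}
These maps form an open subset $\MB^r(M)$ of $\Diff^r(M)$. Those for which $E^c$ has an invariant orientation form an open subset $\MB^r_+(M)$.
\end{defi}

The set $\MB^r_+(M)$ contains the classical robustly transitive perturbations of time-one maps of transitive Anosov flows, and of products of an Anosov map with the identity of the circle \cite{BDU}.

Much is known about the ergodic measures of these systems. Bonatti and Zhang \cite{BZ} showed that their closure is a union of two convex sets, one for each sign of the central exponent. Every ergodic measure is approximated by horseshoes, also in entropy \cite{DGS,YZ}. Entropy and exponent can be prescribed simultaneously \cite{DGRZ,HT}. Crispim and D\'iaz \cite{CD} proved that the aperiodic GIKN measures, a class of zero entropy limits of periodic measures, are dense among the ergodic measures with any given interior exponent.

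These results do not identify the \emph{invariant} measures that can be approximated. The difficulty lies in measures having ergodic components of both signs. D\'iaz, Gelfert, and Santiago \cite{DGS} asked whether the ergodic measures are always dense, that is, whether the invariant measures form a Poulsen simplex. We show that for almost every system there is an obstruction, and we find it exactly.

\begin{notation}
We write $\Minv(f)$ and $\Merg(f)$ for the invariant and the ergodic probabilities, with the weak$^\ast$ topology. We let $\varphi^c\eqdef\log\|Df|_{E^c}\|$, write $S_n\varphi^c$ for its Birkhoff sums, and put $\chi^c(x)\eqdef\lim S_n\varphi^c(x)/n$. The exponent $\chi^c(\mu)\eqdef\int\varphi^c d\mu$ and the entropy $h(\mu)$ are extended to finite invariant measures by homogeneity. Throughout, $2\le r\le\infty$, $d=\dim M$, and $t^+=\max\{t,0\}$.
\end{notation}

\subsection{The closure of the set of ergodic measures}
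For $\mu\in\Minv(f)$ let
\[
\chi^\pm(\mu)\eqdef\int\big(\pm\chi^c(x)\big)^+d\mu(x),\qquad
\kappa(\mu)\eqdef\min\{\chi^+(\mu),\chi^-(\mu)\}.
\]
The number $\kappa(\mu)$ is the amount of central expansion that is cancelled by central contraction. The \emph{balanced entropy} of $\mu$ is the largest entropy carried by a part of $\mu$ with mean exponent zero:
\[
h^0(\mu)\eqdef\sup\{h(\mu')\colon \mu'\text{ invariant},\ 0\le\mu'\le\mu,\ \chi^c(\mu')=0\}.
\]
The words ``almost every'' refer to prevalence \cite{HSY}, see Section~\ref{ss.prev}. A property of almost every diffeomorphism holds in particular on a $C^r$-dense set.

\begin{mtheo}\label{t.A}
For almost every $f\in\MB^r_+(M)$ and every $\mu\in\Minv(f)$, the following are equivalent:
\begin{enumerate}
\item $\mu$ is a limit of ergodic measures;
\item $\mu$ is a limit of hyperbolic periodic measures;
\item $h^0(\mu)\ge\kappa(\mu)$.
\end{enumerate}
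\end{mtheo}

Unlike Ruelle's inequality, condition (3) bounds entropy from \emph{below} by an exponent. The orientation is used only to prove that (3) is necessary. We do not know whether it can be dropped.

\subsection{Level sets of the central exponent}
Let $\Merg^\alpha(f)$ be the set of ergodic measures with exponent $\alpha$, and let $\alpha_{\inf}(f)<0<\alpha_{\sup}(f)$ be the extreme values of the exponent.

\begin{mtheo}\label{t.B}
For almost every $f\in\MB^r_+(M)$ and every $\alpha\in(\alpha_{\inf}(f),\alpha_{\sup}(f))$,
\[
\overline{\Merg^\alpha(f)}=\{\mu\in\Minv(f)\colon\chi^c(\mu)=\alpha,\ h^0(\mu)\ge\kappa(\mu)\}.
\]
In particular, the closure of the set of nonhyperbolic ergodic measures is
\[
\Big\{\mu\in\Minv(f)\colon\chi^c(\mu)=0,\ h(\mu)\ge\tfrac12\textstyle\int|\chi^c(x)|\,d\mu(x)\Big\}.
\]
\end{mtheo}

By \cite[Theorem B]{CD}, these sets are also the closures of the corresponding sets of aperiodic GIKN measures.

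\subsection{Generic versus almost every diffeomorphism}
The two usual notions of typicality give opposite answers to the question in \cite{DGS}.

\begin{mtheo}\label{t.C}
\hfill
\begin{enumerate}
\item For $f$ in a residual subset of $\MB^r(M)$, the periodic measures are dense in $\Minv(f)$.
\item For almost every $f\in\MB^r_+(M)$, no proper convex combination of two periodic measures with exponents of opposite signs is a limit of ergodic measures. Hence $\overline{\Merg(f)}$ is not convex and $\Minv(f)$ is not a Poulsen simplex.
\end{enumerate}
\end{mtheo}

In particular, the conclusion of \cite{ABC} fails on a dense subset of $\MB^1_+(M)$.

Let us explain the threshold. An orbit that imitates a measure with components of both signs passes through \emph{valleys}, where $S_n\varphi^c$ first drops by a large amount $D$ and then recovers. In a monotone one-parameter family, a given itinerary can be such a valley only for a set of parameters of size about $e^{-D}$. Hence about $e^{D}$ itineraries must be available, which is a condition on entropy. Valleys may be nested at arbitrarily many scales, and the main point is to show that their costs add up. For the converse, we show that two horseshoes of different indices almost surely form a heterodimensional cycle when their central dimensions have sum larger than one.

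The role of the sum of dimensions comes from the theory of homoclinic bifurcations on surfaces \cite{PT,MY}. We also borrow the transversality method of Pollicott and Simon \cite{PS} and the energy method for intersections of Kahane and Mattila \cite{Kah,Mat}. Monotone perturbations along an oriented central bundle were used by Gan and Shi \cite{GS} to close orbits.

Section~\ref{s.tools} collects the tools. Section~\ref{s.nec} proves that the inequality in Theorem~\ref{t.A} is necessary. Section~\ref{s.cycles} constructs the cycles, and Section~\ref{s.suf} deduces that the inequality is sufficient. Theorems~\ref{t.B} and~\ref{t.C} are proved in Section~\ref{s.BC}.

\section{Framework and tools}\label{s.tools}

\subsection{Prevalence}\label{ss.prev}
A subset of a complete metric vector space is \emph{shy} if it lies in a Borel set whose translates are all null for some compactly supported probability. Shy sets have empty interior, and countable unions of shy sets are shy. A Borel set is shy if it meets every translate of some finite-dimensional subspace, called a \emph{probe}, in a set of Lebesgue measure zero. See \cite{HSY}.

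The maps $X\mapsto\exp\circ X\circ f_0$, defined for small $C^r$ vector fields $X$, are charts of $\Diff^r(M)$. A property holds for \emph{almost every} diffeomorphism of a set if the exceptions are shy in each of these charts. By second countability, it suffices to check this near each diffeomorphism $f$ of the set.

From now on a chart is fixed, and all families $g_\omega$ are affine in it. Thus $(\omega,x)\mapsto g_\omega(x)$ is $C^2$. A direction in the chart gives a \emph{velocity} $\partial_\omega g_\omega(x)\in T_{g_\omega(x)}M$. The velocity at $f$ can be any prescribed $C^r$ field along $f$, and it can be multiplied by any cutoff function of $x$.

\subsection{Horseshoes and blenders}
Let $f\in\MB^r(M)$. Using an adapted metric \cite{Gou}, we assume that for some $\lambda<1$ and all $g$ near $f$,
\begin{equation}\label{e.dom}
\|Dg|_{E^{ss}}\|\le\lambda\min\{1,e^{\varphi^c}\},\qquad
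\|(Dg|_{E^{uu}})^{-1}\|\le\lambda\min\{1,e^{-\varphi^c}\}.
\end{equation}
Here the bundles and $\varphi^c$ are those of $g$. We measure vectors so that the three bundles are orthogonal.

A \emph{horseshoe} is a totally disconnected, transitive, locally maximal hyperbolic set, possibly a periodic orbit. It is conjugate to an irreducible shift of finite type. We call it \emph{contracting} or \emph{expanding} according to the behavior of $E^c$. We use the following known facts.

\begin{enumerate}[label=(\textbf{P\arabic*}),leftmargin=1.3cm]
\item\label{P1} Saddles of the same type are homoclinically related, by minimality. Hence finitely many horseshoes of the same type lie in a strictly larger horseshoe, see \cite{Ano}.
\item\label{P2} In a horseshoe, the periodic measures are dense and the ergodic measures form a path connected set \cite{Sig70,Sig77}. Each invariant measure is a limit, also in entropy, of ergodic ones \cite{EKW}.
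\item\label{P3} If $\nu$ is ergodic and $\chi^c(\nu)\le0$, there are contracting horseshoes whose entropy is arbitrarily close to $h(\nu)$ and whose invariant measures are all arbitrarily close to $\nu$. The same holds with $\chi^c(\nu)\ge0$ and expanding horseshoes \cite{DGS,YZ,Gel}.
\item\label{P4} Some ergodic measure has zero exponent and positive entropy \cite{BBD}.
\item\label{P5} There are a contracting horseshoe $\Gamma$ and $R>0$ such that, for $g$ near $f$, every closed strong stable disk $\cF^{ss}_R(x)$ of radius $R$ meets $W^u_{\mathrm{loc}}(\Gamma_g)$.
\end{enumerate}
In \ref{P5}, $\Gamma$ is the stable blender-horseshoe and $\Gamma_g$ is its continuation. By minimality, every large strong stable disk contains a disk in-between, and every such disk meets the local unstable set of the blender. Both properties are robust, see \cite{BD,DGS}.

Let $\cP^-$ and $\cP^+$ be the closures of the sets of periodic measures with negative and positive exponent, respectively.

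\begin{lemma}\label{l.onesign}
Suppose that $\chi^+(\mu)=0$. Then there are contracting horseshoes with entropy arbitrarily close to $h(\mu)$ whose measures are all arbitrarily close to $\mu$. In particular $\mu\in\cP^-$, and $\cP^-$ is convex. The symmetric statements hold if $\chi^-(\mu)=0$.
\end{lemma}

\begin{proof}
Approximate $\mu$, also in entropy, by a finite combination of its ergodic components. By \ref{P3} and \ref{P1} we can replace it by a measure on one contracting horseshoe. Now apply \ref{P2}, and \ref{P3} again.
\end{proof}

Thus $\overline{\Merg(f)}=\cP^-\cup\cP^+$, so (1) and (2) in Theorem~\ref{t.A} are always equivalent.

\subsection{Periodic measures generated by a cycle}
We use the Liao--Gan shadowing lemma \cite{Gan} in the following form. Given $\gamma>0$ there is $L>0$ with this property for all small $a>0$: if $S_k\varphi^c(x)\le-\gamma k$ for $1\le k\le n$ and $\dist(x,f^n(x))<a$, then some point fixed by $f^n$ stays $La$-close to the orbit of $x$ up to time $n$.

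\begin{lemma}\label{l.close}
Let $\Lambda^-$ be a contracting and $\Lambda^+$ an expanding horseshoe such that $W^u(\Lambda^-)\cap W^s(\Lambda^+)\ne\emptyset$. Fix $\theta\in(0,1)$ and consider the measures $\theta\nu^-+(1-\theta)\nu^+$, where $\nu^\pm$ is an invariant probability on $\Lambda^\pm$. If they all have negative exponent, one of them belongs to $\cP^-$. If they all have positive exponent, one of them belongs to $\cP^+$.
\end{lemma}

\begin{proof}
The second case is the first one for $f^{-1}$. In the first case, fix a point of the intersection and take the segment of its orbit of length $n$ starting at time $-\lfloor\theta n\rfloor$. Its initial point $x$ satisfies $S_k\varphi^c(x)\le C-8\gamma k$ for $k\le n$, with $C,\gamma>0$ independent of $n$. Restart the segment at a time maximizing $S_k\varphi^c(x)+4\gamma k$. This deletes boundedly many points, so we may assume that $S_k\varphi^c(x)\le-4\gamma k$ for $k\le n$.

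Fix a small $a>0$. By minimality there is $N$, depending only on $a$, such that $f^N(\cF^{uu}_a(f^n(x)))$ contains a point $f^{n+N}(x')$ that is $a/2$-close to $x$. For large $n$, the segment of length $n+N$ of the orbit of $x'$ satisfies the hypotheses of the shadowing lemma. The shadowing periodic orbit has negative exponent. Let $n\to\infty$ and then $a\to0$.
\end{proof}

\subsection{Balanced entropy}

\begin{lemma}\label{l.dual}
Let $\mu=\int\nu\,d\hat\mu(\nu)$ be the ergodic decomposition of $\mu$. Then
\[
h^0(\mu)=\inf_{s\in\bR}\int\big(h(\nu)+s\chi^c(\nu)\big)^+d\hat\mu(\nu).
\]
Moreover, some invariant $\mu'\le\mu$ satisfies $h(\mu')=h^0(\mu)$ and $\chi^+(\mu')=\chi^-(\mu')=\kappa(\mu)$.
\end{lemma}

\begin{proof}
The invariant measures $\mu'\le\mu$ are the measures $\int\vartheta(\nu)\nu\,d\hat\mu$ with $0\le\vartheta\le1$. These functions $\vartheta$ form a weak$^\ast$ compact convex subset of $L^\infty(\hat\mu)$. So the supremum defining $h^0(\mu)$ is attained, and the formula is the minimax theorem for $\int\vartheta\cdot(h+s\chi^c)\,d\hat\mu$.

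Suppose, say, that $\chi^+(\mu)\le\chi^-(\mu)$. Raise a maximizer $\vartheta$ to $1$ on $\{\chi^c\ge0\}$, and then raise it on $\{\chi^c<0\}$ until the exponent vanishes again. The entropy does not decrease.
\end{proof}

\section{Proof of Theorem~\ref{t.A}: Necessity of the inequality}\label{s.nec}

Fix $f\in\MB^r_+(M)$ and a small convex neighborhood $\cU$ of $f$. Using the orientation, choose a direction whose velocity has central coordinate at least $2c_0>0$, at all points and for all $g\in\cU$. This is our probe. Each line in this direction meets $\cU$ in a family $(g_t)_{t\in J}$.

Let $\epsilon_0$ be the constant of Lemma~\ref{l.rigid} below. Shrinking $\cU$, we assume that $J\subset[0,\epsilon_0]$. Fix a finite cover $\mathcal Q$ of $M$ by open sets of diameter less than $\epsilon_0$.

Given $\ell\ge1$, a \emph{letter} is a tuple $a=(Q_0,\dots,Q_{\ell-1})\in\mathcal Q^\ell$. It is a \emph{name} of $x$ for $g$ if $g^i(x)\in Q_i$ for all $i$. Finite words of letters name longer orbit segments in the same way. A \emph{code} is a positive rational function $p$ on the letters with $\sum_ap(a)\le1/4$. Let
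\[
\mathfrak c(x)\eqdef\min\{-\log p(a)\colon a\text{ is a name of }x\}.
\]
This function is bounded and upper semicontinuous in $(g,x)$. The main step is the following.

\begin{prop}\label{p.valley}
Fix a code and $\delta\in(0,1)$. For almost every $g\in\cU$ there is $D_\ast\in\mathbb N$ such that
\begin{equation}\label{e.valley}
\int(\mathfrak c+s\,S_\ell\varphi^c)^+d\nu+\delta(1+|s|)\ \ge\ \frac{1-\delta}{m}\int(\pm S_{m\ell}\varphi^c-D_\ast)^+d\nu
\end{equation}
for all $s\in\bR$, all $m\ge1$, and all hyperbolic periodic measures $\nu$ of $g$. The sign is opposite to that of $\chi^c(\nu)$.
\end{prop}

We first deduce the necessity. The proposition is proved in Sections~\ref{ss.rigid} and~\ref{ss.nested}.

\subsection{Proof that (2) implies (3)}
Almost every $g\in\cU$ satisfies the proposition for all codes and all rational $\delta$. Fix such a $g$, and let $\mu\in\cP^\mp$. By semicontinuity, \eqref{e.valley} holds for $\mu$. Letting $m\to\infty$ and then $\delta\to0$, we get for every code
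\[
\frac1\ell\int(\mathfrak c+s\,S_\ell\varphi^c)^+d\mu\ge\chi^\pm(\mu)\ge\kappa(\mu).
\]
Choose a Borel partition $\{Q'\colon Q\in\mathcal Q\}$ with $Q'\subset Q$. For each $\ell$ choose a code with
\[
p(Q_0,\dots,Q_{\ell-1})\ge\tfrac18\,\mu\Big(\bigcap_i g^{-i}(Q_i')\Big).
\]
By the Shannon--McMillan--Breiman theorem, $\mathfrak c/\ell$ is bounded above by functions that converge in $L^1(\mu)$. Their limit at $x$ is at most the entropy of the ergodic component of $x$. Hence $\int(h+s\chi^c)^+d\hat\mu\ge\kappa(\mu)$ for every $s$, and Lemma~\ref{l.dual} gives $h^0(\mu)\ge\kappa(\mu)$. \qed

\subsection{A deep valley determines the parameter}\label{ss.rigid}

\begin{lemma}\label{l.rigid}
There are $\epsilon_0\in(0,1)$ and $C>0$ with the following property. Let $(x_k)_{k=0}^n$ and $(x_k')_{k=0}^n$ be orbit segments of $g_t$ and $g_{t'}$, with $|t-t'|\le\epsilon_0$ and $\dist(x_k,x_k')\le\epsilon_0$ for all $k$. Suppose that the sums $S_k=S_k\varphi^c(x_0)$ satisfy
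\begin{equation}\label{e.shape}
\max_kS_k\le\min\{S_0,S_n\}+B,\qquad\max_kS_k-\min_kS_k\ge D>B.
\end{equation}
If $\dist(x_k,x_k')\le e^{-B}/(Cn)$ for $k=0$ and $k=n$, then $|t-t'|\le Ce^{-D}$.
\end{lemma}

\begin{proof}
Let $\tau=|t'-t|$. Reversing both the parameter and the orientation if necessary, assume that $t'>t$. Write
\[
v_k=\exp_{x_k}^{-1}(x_k')=(v_k^s,v_k^c,v_k^u),\qquad v_k^c\in\bR,
\]
in the splitting of $g_t$. Since the family is $C^2$,
\begin{equation}\label{e.taylor}
v_{k+1}=Dg_t(v_k)+\tau\,\partial_tg_t(x_k)+O(|v_k|^2+\tau^2).
\end{equation}
Let $\varsigma_k=\exp(S_k-\max_iS_i)\le1$ and $\varrho=1/(10C_1n)$, where $C_1$ is the constant in \eqref{e.central} below, which does not depend on $\varrho$. If $C$ is large, then $|v_k|\le\varrho\varsigma_k$ for $k=0$ and $k=n$.

We first bound the hyperbolic components. For a large constant $A$, we claim that
\[
|v_k^s|\le\tfrac12b_k,\qquad\text{where}\quad b_k\eqdef|v_k^c|+|v_k^u|+A\tau+2\varrho\varsigma_k.
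\]
This holds for $k=0$. If it holds for $k$, the last two terms of \eqref{e.taylor} have size $O((A^{-1}+\epsilon_0)b_k)$. Up to errors of this size, \eqref{e.dom} gives
\[
|v^s_{k+1}|\le\lambda m_k|v_k^s|,\qquad b_{k+1}\ge m_kb_k,\qquad\text{where } m_k=\min\{1,e^{\varphi^c(x_k)}\}.
\]
So the claim follows by induction when $A$ is large and $\epsilon_0$ is small. Backward induction from $k=n$ gives the same inequality with $s$ and $u$ exchanged. Adding the two, we get $|v_k|=O(|v_k^c|+\tau+\varrho\varsigma_k)$.

For small $\epsilon_0$, the central component of \eqref{e.taylor} now gives
\begin{equation}\label{e.central}
v^c_{k+1}\ge e^{\varphi^c(x_k)}\big(v_k^c-C_1(v_k^c)^2-C_1\varrho^2\varsigma_k^2\big)+c_0\tau.
\end{equation}
The map $v\mapsto v-C_1v^2$ is increasing for $v\le1/(2C_1)$, and all $v_k^c$ lie in this range. Hence the numbers $u_k=v_k^c/\varsigma_k$ satisfy
\[
u_k\ge w\ \text{ and }\ |w|\le3\varrho\quad\Longrightarrow\quad u_{k+1}\ge w-\frac\varrho n+\frac{c_0\tau}{\varsigma_{k+1}}.
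\]
As $u_0\ge-\varrho$, we get $u_k\ge-\varrho-k\varrho/n$ for all $k$. Suppose that $c_0\tau e^D\ge5\varrho$. At a time $k\ge1$ where $S_k$ is minimal we have $\varsigma_k\le e^{-D}$, so $u_k\ge3\varrho$. It follows that $u_n\ge2\varrho$, which contradicts $|u_n|\le\varrho$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.valley}}\label{ss.nested}
For fixed $D_\ast$, the failure of \eqref{e.valley} for some $s,m,\nu$ is an open condition on $g$. So the exceptional set is Borel, and it suffices to treat almost every $t$ in a family $(g_t)_{t\in J}$. Constants may now depend on $\ell$.

Let $B=\ell\sup|\varphi^c|$, the supremum being taken over $\cU\times M$. For a word $w$ with $|w|$ letters and $D>B$, let $P_D(w)$ be the set of $t\in J$ for which $w$ names an orbit segment of $g_t$ satisfying \eqref{e.shape}. This set is empty unless $|w|\ge D/B$. Classify the segments by the positions of their two ends and apply Lemma~\ref{l.rigid}. This shows that
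\begin{equation}\label{e.cover}
P_D(w)\text{ is covered by }C|w|^{2d}\text{ intervals of length }e^{-D}.
\end{equation}

\subsubsection*{Weights on words}
Let $D_j=j^2$. For $t\in[0,1)$, let $I_j(t)$ be the dyadic interval containing $t$ whose length is in $(e^{-D_j}/2,e^{-D_j}]$. Fix a large $j_0$. We define weights $W_j(w,t)$ for $j\ge j_0$, depending on $t$ only through $I_j(t)$.

Let $W_{j_0}(w,t)=p(w)$ if $w$ is a single letter, and $W_{j_0}(w,t)=0$ otherwise. Given the weights of levels less than $j$, let
\[
W_{<j}(w,t)\eqdef\sum\prod_{i}W_{j_i}(w_i,t).
\]
The sum is over all factorizations $w=w_1\cdots w_k$, $k\ge1$, and all choices of levels $j_0\le j_i<j$. Then put
\[
W_j(w,t)\eqdef
\begin{cases}
e^{D_j-D_{j-1}}\,|w|^{-2d-1}\,W_{<j}(w,t)&\text{if }I_j(t)\cap P_{D_j}(w)\ne\emptyset,\\
0&\text{otherwise.}
\end{cases}
\]

\begin{claim}\label{c.weights}
Outside a set of parameters $t$ of measure at most $C/j_0$, all weights are at most $1$.
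\end{claim}

\begin{proof}
Let $Z_j(t)=\sum_wW_j(w,t)$ and $G_j=\{t\colon\sum_{i<j}Z_i(t)\le1/2\}$. The set $G_j$ is a union of intervals $I_{j-1}(t)$. On it, $\sum_wW_{<j}(w,t)\le\sum_{k\ge1}2^{-k}=1$. By \eqref{e.cover}, the condition $I_j(t)\cap P_{D_j}(w)\neq\emptyset$ holds on a proportion at most $C|w|^{2d}e^{D_{j-1}-D_j}$ of each such interval. Only words with $|w|\ge D_j/B$ contribute, so
\[
\int_{G_j}Z_j\,dt\le C/j^2\qquad\text{for }j>j_0.
\]
Since $Z_{j_0}\le1/4$, a parameter outside some $G_j$ satisfies $\sum_{j>j_0}Z_j\mathbf 1_{G_j}>1/4$. The claim follows from Markov's inequality.
\end{proof}

Thus, for almost every $t\in J$, there are arbitrarily large $j_0$ for which all weights are at most $1$. Fix such $t$ and $j_0$, and let $g=g_t$ and $D_\ast=D_{j_0+1}$.

\subsubsection*{Valleys of a periodic orbit}
Let $x$ be a point of a periodic orbit with measure $\nu$, and assume that $\chi^c(\nu)<0$. Let $n$ be $m$ times its period. For $i\in\mathbb Z$, let $a_i$ be a name of $g^{i\ell}(x)$ realizing $\mathfrak c$, chosen periodically. Write $\mathfrak c_i=-\log p(a_i)$. Define $\Sigma_i$ by
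\[
\Sigma_0=0,\qquad\Sigma_{i+1}-\Sigma_i=S_\ell\varphi^c(g^{i\ell}(x)).
\]

Suppose that $\{i+1,\dots,i'-1\}$ is a finite component of a sublevel set $\{\Sigma<y\}$, and that the minimum of $\Sigma$ on it is $y-D$. We then call $[i,i')$ a \emph{valley of depth $D$}, with word $w=a_i\cdots a_{i'-1}$. Note that $|\Sigma_{i'}-\Sigma_i|\le B$, and that $t\in P_D(w)$ if $D>B$.

Two components of sublevel sets are nested, or else disjoint and not adjacent. It follows that distinct valleys of equal depth are disjoint, and that if two valleys meet, the deeper one contains the other. Let $N(D)$ be the number of valleys of depth $D$ modulo translation by $n$. A valley contains valleys of all smaller depths, so $N$ is nonincreasing. It vanishes for large $D$.

\begin{claim}\label{c.cross}
$\displaystyle\int_{D_\ast}^\infty N(D)\,dD\ge\sum_{0\le k<n/m}\big(\Sigma_{(k+1)m}-\Sigma_{km}-D_\ast\big)^+$.
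\end{claim}

\begin{proof}
For a fixed component, $D$ and $y$ differ by a constant. So the integral counts, modulo translation and with respect to $dy$, the finite components of $\{\Sigma<y\}$ of depth larger than $D_\ast$. Suppose that $\Sigma_{km}+D_\ast<y\le\Sigma_{(k+1)m}$. The component containing $km$ has its right end in $[km,(k+1)m)$, so it determines $k$. It is finite because $\Sigma_i\to+\infty$ as $i\to-\infty$, and its depth exceeds $D_\ast$.
\end{proof}

From now on we consider only the valleys $v$ whose depth is $D_{j}$ for some $j=j(v)>j_0$. Factor the word $w$ of such a valley into the words of its maximal subvalleys of lower level and the remaining single letters. By induction on the level,
\[
0\ge\log W_{j(v)}(w,t)\ge-\sum_{i\in v}\mathfrak c_i+\sum_{v'\subset v}\Big(2j(v')-1-(2d+1)\log|v'|\Big),
\]
where the last sum includes $v$ itself. We use the inequality $\log z\le\log A+z/A$ with $A=(2d+1)j^2/\delta$. If $j_0$ is large, it gives for $j=j(v')$
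\[
2j-1-(2d+1)\log|v'|\ge(1-\delta)(D_{j+1}-D_j)-\delta|v'|/j^2.
\]
In one period, the valleys of each level have total length at most $n$. Let $V$ be the union of the maximal valleys, modulo $n$. Summing over them, we obtain
\[
\sum_{i\in V}\mathfrak c_i+\delta n\ge(1-\delta)\sum_{j>j_0}(D_{j+1}-D_j)N(D_j)\ge(1-\delta)\int_{D_\ast}^\infty N(D)\,dD.
\]

There are at most $nB/D_\ast$ maximal valleys in a period, and $\Sigma$ changes by at most $B$ across each of them. We may assume that $B^2/D_\ast\le\delta$. Hence
\[
\sum_{i\in V}\mathfrak c_i\le\sum_{0\le i<n}\big(\mathfrak c_i+s(\Sigma_{i+1}-\Sigma_i)\big)^++\delta|s|n.
\]
Combine the last two inequalities with Claim~\ref{c.cross}, divide by $n$, and average over the points $x$ of the orbit. This is \eqref{e.valley}.

If $\chi^c(\nu)>0$, only Claim~\ref{c.cross} changes. Now $\Sigma_i\to+\infty$ as $i\to+\infty$. Using the component containing $(k+1)m$, we get the terms $(\Sigma_{km}-\Sigma_{(k+1)m}-D_\ast)^+$. This proves the proposition. \qed

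\section{Heterodimensional cycles for almost every diffeomorphism}\label{s.cycles}

For a horseshoe $\Lambda$, let $\bar\chi(\Lambda)$ be the maximum of $|\chi^c|$ over its invariant probabilities. Its \emph{central dimension} is
\[
d^c(\Lambda)\eqdef h_{\mathrm{top}}(f,\Lambda)/\bar\chi(\Lambda).
\]
In this section we prove the following result, which needs no orientation.

\begin{teo}\label{t.cycle}
Let $f\in\MB^r(M)$. Let $\Lambda_0^-$ be a contracting and $\Lambda_0^+$ an expanding horseshoe, both of positive entropy, with
\[
d^c(\Lambda_0^-)+d^c(\Lambda_0^+)>1.
\]
Let $\cV^\pm$ be open sets of probabilities on $M$ containing all invariant probabilities of $\Lambda_0^\pm$. Then there are horseshoes $\Lambda^\pm$ of the same types and a neighborhood $\cU$ of $f$ such that
\begin{enumerate}
\item for all $g\in\cU$, the invariant probabilities of $\Lambda_g^\pm$ belong to $\cV^\pm$; and
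\item $W^u(\Lambda_g^-)\cap W^s(\Lambda_g^+)\ne\emptyset$ for almost every $g\in\cU$.
\end{enumerate}
\end{teo}

Write $d^u=\dim E^{uu}$ and $d^s=\dim E^{ss}$. The \emph{$\sigma$-energy} of a measure $\beta$ on $\bR^d$ is
\[
I_\sigma(\beta)=\iint|x-y|^{-\sigma}d\beta(x)\,d\beta(y).
\]
We construct measures of finite energy on $W^u(\Lambda^-)$ and $W^s(\Lambda^+)$. By itself this would give intersections only with positive probability. To reach probability one, we use the blender to spread small copies of $W^u(\Lambda^-)$ evenly along a disk of dimension $d^u+1$.

\subsection{Routes through the blender}\label{ss.routes}
Fix an expanding saddle $q$ and a point $z_0\in W^u(q)$ outside its orbit $\cO(q)$. Let $\Theta$ be the union of $\Gamma$, of $\cO(q)$, of the points $f^{-k}(z_0)$ with $k\ge2$, and of the orbits that meet the compact set $W^u_{\mathrm{loc}}(\Gamma)\cap\cF^{ss}_R(\cO(q))$. The set $\Theta$ is compact and does not contain $f^{-1}(z_0)$. A horseshoe not containing $q$ can meet $\Theta$ only in $\Gamma$.

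Let $\Delta$ be a small disk around $z_0$ in $W^u(q)$, with continuation $\Delta_g$. It has dimension $d^u+1$. Take coordinates $\bR^{d^u}\times\bR^{d^s+1}$ centered at $z_0$, whose axes are tangent to $E^{uu}$ and $E^{ss}\oplus E^c$. Near $z_0$, strong unstable leaves are $1$-Lipschitz graphs over the first factor.

\begin{lemma}\label{l.route}
There is $K>0$ such that the following holds for all small $\epsilon>0$ and all neighborhoods $U$ of $\Theta$. Let $\Delta$ be small, $g$ close to $f$, $z\in\Delta_g$, and $\rho>0$ small. Then there are a $g$-orbit $(y_k)$ and $n_\rho\le K\log(1/\rho)$ such that
\begin{enumerate}
\item $\dist(y_0,z)\le\rho$, and $y_k\in U$ for all $k\le-2$;
\item $\dist(y_{-n_\rho},\Gamma_g)\to0$ as $\rho\to0$, uniformly in $z$;
\item the sums $\sum_{i=-n_\rho}^{k-1}(\varphi^c(y_i)+\epsilon)$, for $-n_\rho\le k\le0$, are at most $K$, and for $k=0$ the sum belongs to $[\log\rho-K,\log\rho]$.
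\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_0$ be the least integer with $\lambda^{k_0}R\le\rho$. By \ref{P5}, choose
\[
y_{-k_0}\in\cF_R^{ss}(g^{-k_0}(z))\cap W^u_{\mathrm{loc}}(\Gamma_g).
\]
Since $g^{-k_0}(z)$ is close to $\cO(q)$, this point is close to $W^u_{\mathrm{loc}}(\Gamma)\cap\cF^{ss}_R(\cO(q))$. Its past approaches $\Gamma_g$ and its future approaches the orbit of $z$, at uniform rates. This gives (1).

There are uniform $C,\gamma>0$ such that a Birkhoff sum of $\varphi^c$ of length $k$ is at most $C-2\gamma k$ before time $-k_0$, and at least $-C$ between times $-k_0$ and $0$. Take $\epsilon<\gamma$. Let $n_\rho\ge k_0$ be the least integer for which the full sum in (3) is at most $\log\rho$. Then (3) holds and $n_\rho=O(\log(1/\rho))$. Also $n_\rho-k_0\to\infty$, which gives (2).
\end{proof}

We call the segment $y_{-n_\rho},\dots,y_0$ a \emph{route} to $z$ at scale $\rho$.

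\begin{remark}[Sending a leaf along a route]\label{r.send}
Let $\epsilon_1$ be small with respect to $\epsilon$. Let $W$ be a local strong unstable leaf centered at a point $\epsilon_1$-close to $y_{-n_\rho}$, and apply the graph transform along the route. At each step, the distance from the graph to $y_k$, measured along $E^{ss}\oplus E^c$, is multiplied by at most $e^{\varphi^c(y_k)+\epsilon}$. By (3) it remains $O(\epsilon_1)$ and ends below $\rho$.

Hence $g^{n_\rho}(W)$ contains a graph over the ball of radius $\rho$ in $\bR^{d^u}$ centered at the first coordinate of $z$. This graph lies within $O(\rho)$ of $z$. The backward orbits of its points $O(\epsilon_1)$-shadow first the route and then the backward orbit of the center of $W$. The same holds for any map near $g$ that agrees with $g$ near the route.
\end{remark}

\subsection{A horseshoe with one parameter for each leg}\label{ss.legs}
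Write $\Lambda_0=\Lambda_0^-$, and let $h$ be its entropy and $\bar\chi=\bar\chi(\Lambda_0)$. Fix $0<\sigma<\min\{1,d^c(\Lambda_0)\}$, and then $\epsilon>0$ such that
\begin{equation}\label{e.eps}
\sigma(\bar\chi+7\epsilon)<h-\epsilon,\qquad\sigma(1+7K\epsilon)<1.
\end{equation}
By \ref{P1}, take a horseshoe $\widehat\Lambda$ strictly containing $\Lambda_0\cup\Gamma$, and identify it with a shift of finite type. Choose $o\in\widehat\Lambda\setminus(\Lambda_0\cup\Gamma)$ homoclinic to a periodic orbit of $\Lambda_0$. A long central word of $o$ occurs only once in $o$, and never in $\Lambda_0\cup\Gamma$. It will serve as a marker.

Choose a small $\epsilon_0>0$, unrelated to the one in Section~\ref{s.nec}, and then integers $\ell\gg L\gg1$. Let $\cA$ be the set of words of length $\ell$ that begin with $o_{[0,L)}$, end with $o_{[-L,0)}$, and are admissible for $\Lambda_0$ after $L/2$ symbols are deleted at each end. We call them \emph{legs}. For suitable arbitrarily large $\ell$,
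\[
\#\cA\ge e^{\ell(h-\epsilon)}.
\]
In a concatenation of legs, the marker occurs exactly at the junctions. The concatenations form a horseshoe $\Lambda^-\subset\widehat\Lambda$. If $\ell$ is large, its measures belong to $\cV^-$, and the sum of $\varphi^c$ along a leg is at least $-\ell(\bar\chi+\epsilon)$.

For $b\in\cA$, let $Z_b\subset\widehat\Lambda$ be the cylinder of points whose past ends with $b$ and whose future begins with $o_{[0,L)}$. These cylinders are close to $o$, pairwise disjoint, and disjoint from $\Gamma$. Choose cutoff functions $\psi_b$ equal to $1$ near $f^{-1}(Z_b)$, and equal to $0$ near the rest of $\widehat\Lambda\cup\Theta\cup\{f^{-1}(z_0)\}$. Fix, independently of $\epsilon_0$, $L$, and $\ell$, a direction whose velocity $Y$ is a unit central vector at $f^{-1}(o)$. Through each $g$ near $f$ we get a family $g_\omega$, $\omega\in\bR^{\cA}$, with
\[
\partial g_\omega/\partial\omega_b=\psi_b\,Y.
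\]
Take $\epsilon_1$ much smaller than $\epsilon_0$ and than the neighborhoods where the $\psi_b$ are locally constant. Finally, take $g$ close to $f$ and let $\omega$ be uniformly distributed in a small cube around $0$. We write $\mathbb P$ and $\mathbb E$ for probability and expectation in $\omega$.

\begin{defi}[Fans]
Fix a future in $\widehat\Lambda$ that begins with a leg followed by $o_{[0,L)}$, and an integer $n_1\ge\ell$. Given a left-infinite sequence $\mathbf a$ of legs, take the point with past $\mathbf a$ and this future. Consider, for $g_\omega$, the local strong unstable leaf of the $n_1$-th iterate of its continuation. We either restrict these leaves, in coordinates as above, to graphs over a common ball that are $\epsilon_1$-close to their centers, or send them all along one route. The resulting graphs $\xi\mapsto x(\mathbf a,\xi,\omega)$ form a \emph{fan}. Its \emph{measure} is the image of the product of the uniform Bernoulli measure in $\mathbf a$ and the normalized Lebesgue measure in $\xi$.
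\end{defi}

For small $\rho$, every route carries a fan with $n_1$ bounded independently of $z$ and $\rho$. Indeed, let the future pass through a connecting word and then copy the itinerary of a point of $\Gamma_g$ close to $y_{-n_\rho}$, starting a fixed large number of steps in the past of that point.

\begin{prop}\label{p.energy}
The measure $\beta$ of a fan satisfies $\mathbb E\,I_{d^u+\sigma}(\beta)<\infty$. For the above fans along routes at scale $\rho$,
\[
\mathbb E\,I_{d^u+\sigma}(\beta)\le C'\rho^{-d^u-1},
\]
where $C'$ does not depend on $z$ or $\rho$.
\end{prop}

\subsection{Proof of Proposition~\ref{p.energy}}
We treat fans along routes. Without a route the proof is the same with $n_\rho=0$, and the second condition in \eqref{e.eps} is not needed. The constants $C,c$ and those in $O(\cdot)$ do not depend on $\epsilon_0$, $L$, or $\ell$. The constants $C',c'$ may depend on all the choices of Section~\ref{ss.legs}.

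Fix $\xi$ and two pasts $\mathbf a,\mathbf a'$ whose last $j\ge0$ legs agree and whose preceding legs are $b\ne b'$. Let $(x_k)$ and $(x_k')$ be the $g_\omega$-orbits of $x_0=x(\mathbf a,\xi,\omega)$ and $x_0'=x(\mathbf a',\xi,\omega)$. The legs $b,b'$ end at time $-n$, where
\[
n=j\ell+n_1+n_\rho.
\]
The itineraries agree from time $-n-L$ on, so the two orbits are $\epsilon_0$-close for $-n\le k\le0$. In local coordinates, let $v_k=x_k-x_k'$. Let $S_k=\sum_{i=-n}^{k-1}\varphi^c(x_i)$, and let $S$ be the value of $S_0$ at $\omega=0$. By continuity, $|S_0-S|\le\epsilon n$ for all $\omega$.

By the implicit function theorem in the space of bounded sequences, both backward orbits are $C^1$ in $\omega$. A dot denotes the derivative with respect to $\omega_b$.

\begin{claim}\label{c.trans}
If $|v_0|<\delta_0\eqdef c'e^{S-3\epsilon n}$, then $|\dot v_0|\le Ce^{S_0}$, and the central component of $\dot v_0$ has size at least $c\,e^{S_0}$.
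\end{claim}

\begin{proof}
We have
\begin{equation}\label{e.var}
\dot x_{k+1}=Dg_\omega(x_k)\,\dot x_k+\psi_b(x_k)Y(x_k).
\end{equation}
So the strong stable and central components of $\dot x_k$ are sums of images of earlier impulses $\psi_bY$. All impulses occur before the route, while the orbit follows the contracting horseshoe $\widehat\Lambda$. By Lemma~\ref{l.route}(3), these sums are bounded by $C$. Since $\xi$ is fixed, the strong unstable component of $\dot x_0$ is bounded as well. Solving \eqref{e.var} backwards bounds that component at all earlier times. Thus $|\dot x_k|\le C$, and likewise $|\dot x_k'|\le C$.

Let $\eta_k$ be the covector at $x_k$ that vanishes on $E^{ss}\oplus E^{uu}$, is invariant under $Dg_\omega$, and has norm one at $k=-n$. Then $|\eta_k|=e^{-S_k}$. The first orbit receives an impulse when it arrives at time $-n$, and the second does not. All earlier impulses are at least $\ell$ steps old, so their central components are exponentially small in $\ell$. The splittings at $x_{-n}$ and $x_{-n}'$ are close. Therefore, if $\epsilon_0$ is small and $\ell$ is large,
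\[
|\eta_{-n}(\dot v_{-n})|\ge1/2.
\]
From time $-n$ on, the orbits receive impulses at the same moments. Since $g_\omega$ is $C^2$, subtracting the two equations \eqref{e.var} gives
\begin{equation}\label{e.var2}
\dot v_{k+1}=Dg_\omega(x_k)\,\dot v_k+O(|v_k|),\qquad-n\le k<0.
\end{equation}

To bound the error, write $v_{k+1}=B_kv_k$, where $B_k$ is linear and $O(\epsilon_0)$-close to $Dg_\omega(x_k)$. The sequence $(B_k)$ has a dominated splitting close to $E^{ss}\oplus(E^c\oplus E^{uu})$. Estimate the first component of $v_k$ forwards from time $-n$, and the second backwards from time $0$. For a fixed $\lambda_1\in(\lambda,1)$ we get
\[
e^{-S_k}|v_k|\le C\epsilon_0\lambda_1^{k+n}+Ce^{\epsilon n-S_0}|v_0|.
\]
Hence $\sum_ke^{-S_k}|v_k|\le C\epsilon_0+Cc'ne^{-\epsilon n}$, which is small if $\epsilon_0$ and $c'$ are small.

Applying the covectors to \eqref{e.var2} now gives $1/4\le|\eta_0(\dot v_0)|\le C$. By \eqref{e.dom} and \eqref{e.var2}, the strong stable component of $\dot v_0$ is $O(e^{S_0})$. The strong unstable component is bounded by the other two, because the $\bR^{d^u}$-coordinate of $\dot v_0$ vanishes.
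\end{proof}

Let $\omega_b$ vary, with the other parameters fixed. The splitting at $x_0$ is almost constant. By the claim, on each component of $\{|v_0|<\delta_0\}$ a fixed linear coordinate of $v_0$ is monotone, with speed at least $ce^{S-\epsilon n}$. On these components we also have $|\dot v_0|\le Ce^{S+\epsilon n}$, so at most $C'e^{4\epsilon n}$ of them meet $\{|v_0|<\delta_0/2\}$. Therefore
\[
\mathbb P(|v_0|<\delta)\le C'\delta\,e^{-S+5\epsilon n}
\]
for $\delta\le\delta_0/2$, and trivially for larger $\delta$. The bound on the legs and Lemma~\ref{l.route} give
\[
-S+5\epsilon n\le j\ell(\bar\chi+7\epsilon)+(1+7K\epsilon)\log(1/\rho)+C'.
\]
Since $\sigma<1$, the second condition in \eqref{e.eps} yields
\begin{equation}\label{e.moment}
\mathbb E\,|v_0|^{-\sigma}\le C'\rho^{-1}e^{\sigma j\ell(\bar\chi+7\epsilon)}.
\end{equation}

The leaves are Lipschitz graphs, so
\[
|x(\mathbf a,\xi,\omega)-x(\mathbf a',\xi',\omega)|\ge c\max\{|\xi-\xi'|,|v_0|\}.
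\]
Raise this to the power $-d^u-\sigma$ and average over $\xi'$. The result is at most $C\rho^{-d^u}|v_0|^{-\sigma}$. Two random pasts share their last $j$ legs with probability at most $e^{-j\ell(h-\epsilon)}$. By \eqref{e.moment} and the first condition in \eqref{e.eps}, the sum over $j$ converges and is at most $C'\rho^{-d^u-1}$. \qed

\subsection{An intersection lemma}
Consider a family of embeddings $\Phi_{T,t}$ of a ball around $0\in\bR^d$, with $\Phi_{0,0}=\mathrm{id}$. The parameters are a small $d\times d$ matrix $T$ and a small vector $t$. We assume that the derivative of $\Phi_{T,t}(x)$ in each unit direction $(\dot T,\dot t)$ is $C^1$-close to $\dot Tx+\dot t$, as a function of $x$. The measures below are probabilities supported in a much smaller ball.

\begin{lemma}\label{l.inter}
Let $\sigma_1,\sigma_2>0$ satisfy $\sigma_1+\sigma_2=d$. Suppose that
\begin{enumerate}
\item the measures $\beta_k^-$ have bounded $\sigma_1$-energies and converge to a measure equivalent to the volume on a disk $\Delta$;
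\item $I_{\sigma_2}(\beta^+)<\infty$, and $\beta^+$ is an average of measures equivalent to the volumes on a $C^1$-compact family of disks of dimension $d-\dim\Delta$;
\item each disk of this family meets $\Delta$ transversely, at a point interior to both.
\end{enumerate}
Then for almost every $(T,t)$ in a neighborhood of $(0,0)$, there is $k$ such that $\Phi_{T,t}(\supp\beta_k^-)$ meets $\supp\beta^+$. Any small neighborhood on which the intersections in (3) persist will do.
\end{lemma}

\begin{proof}
Let $t=\tau(T,x,y)$ solve $\Phi_{T,t}(x)=y$. Let $m_k$ be the image of $\mathrm{Leb}\times\beta_k^-\times\beta^+$ under $(T,x,y)\mapsto(T,\tau(T,x,y))$, where $T$ ranges over a small ball. Fix $x,x',y,y'$ and $\delta>0$, and consider the set of $T$ with
\[
|\tau(T,x,y)-\tau(T,x',y')|<\delta.
\]
Put $\Psi(T)=\Phi_{T,\tau}(x')-\Phi_{T,\tau}(x)$, where $\tau=\tau(T,x,y)$. On the set in question, $\Psi(T)=y'-y+O(\delta)$. The derivative of $\Psi$ differs from $\dot T\mapsto\dot T(x'-x)$ by a small multiple of $|x'-x|$. By Fubini's theorem, the set has measure at most $C\delta^d|x-x'|^{-d}$. It is empty unless $|y-y'|\le C(|x-x'|+\delta)$. In all cases, its measure is at most
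\[
C\delta^d\max\{|x-x'|,|y-y'|\}^{-d}\le C\delta^d|x-x'|^{-\sigma_1}|y-y'|^{-\sigma_2}.
\]
Integrate in $x,x',y,y'$. This bounds the $L^2$ norms of the averages of $m_k$ over $\delta/2$-balls in $t$, uniformly in $\delta$ and $k$. So the $m_k$ have densities bounded in $L^2$. Hence they converge weakly in $L^2$ to the measure $m$ defined in the same way from $\lim\beta_k^-$.

Let $N$ be the set of parameters in the neighborhood for which the conclusion fails. Then $m_k(N)=0$ for all $k$, and so $m(N)=0$. For fixed $T$ and each disk $\Delta'$ in (2), the map $\tau(T,\cdot,\cdot)\colon\Delta\times\Delta'\to\bR^d$ is Lipschitz between spaces of equal dimension. Its image contains the slice $\{t\colon(T,t)\in N\}$. If this slice has positive Lebesgue measure, so does its preimage. Thus $m(N)=0$ implies that $N$ is Lebesgue null.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t.cycle}}
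Choose $\sigma^\pm$ with $0<\sigma^\pm<\min\{1,d^c(\Lambda_0^\pm)\}$ and $\sigma^-+\sigma^+=1$.

First apply Section~\ref{ss.legs}, without routes, to $f^{-1}$, $\Lambda_0^+$, and $\sigma^+$. We obtain horseshoes $\Lambda^+\subset\widehat\Lambda^+$ and parameters $\omega^+$. Proposition~\ref{p.energy} applies to the inverse family. Indeed, its velocity is $-Dg^{-1}(\psi_bY)\circ g^{-1}$, which is again a cutoff times a $C^1$ field with nonzero central component near the marker.

Choose an expanding saddle $q\notin\widehat\Lambda^+$ and a periodic point $p^+\in\Lambda^+$. By \ref{P1}, there is a transverse intersection $z_0$ of $W^u(q)$ and $W^s(\cO(p^+))$. With these $q$ and $z_0$, apply Sections~\ref{ss.routes} and~\ref{ss.legs} to $\Lambda_0^-$ and $\sigma^-$. We obtain $\Lambda^-\subset\widehat\Lambda^-$ and parameters $\omega^-$. We take the cutoffs attached to $\widehat\Lambda^\pm$ to vanish near $\widehat\Lambda^\mp\cup\Theta\cup\{f^{-1}(z_0)\}$.

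Let $V$ be a small closed ball around $f^{-1}(z_0)$. We take it disjoint from $\Theta\cup\widehat\Lambda^-\cup\widehat\Lambda^+$, from the forward orbit of $z_0$, and from the supports of the cutoffs. Add parameters $(T,t)$ whose velocities are supported in $V$, and which move $f(x)$ by the affine vector fields when $f(x)$ is near $z_0$. The parameters $(\omega^-,\omega^+,T,t)$ span our probe. Let $\cU$ be a small neighborhood of $f$, so that (1) holds, and fix $g\in\cU$.

Take a grid in $\Delta_g$ whose mesh is a large constant times $\rho$. It has about $\rho^{-d^u-1}$ points. For each grid point, take the fan along a route to it at scale $\rho$. Let $\beta_\rho^-$ be the average of the measures of these fans. As $\rho\to0$, it converges to a smooth volume on $\Delta_g$.

Consider its energy of exponent $\sigma_1=d^u+\sigma^-$. Pairs of points in different fans contribute at most a constant times
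\[
\iint_{\Delta_g\times\Delta_g}|z-z'|^{-\sigma_1}dz\,dz',
\]
which is finite because $\sigma_1<d^u+1$. By Proposition~\ref{p.energy}, pairs in the same fan contribute in expectation at most $C'\rho^{d^u+1}\rho^{-d^u-1}=C'$. By Fatou's lemma, for almost every $\omega^-$ the energies are bounded along some sequence $\rho\to0$.

Next, take a fan for $g_\omega^{-1}$ made of small strong stable disks near a high forward iterate of $z_0$. We let its common itinerary follow $p^+$ for a long time, so that these disks are close to $W^s(\cO(p^+_g))$. Pull the fan back to $z_0$, and let $\beta^+$ be the resulting measure. Its disks cross $\Delta_g$ transversely. For almost every $\omega^+$, it has finite energy of exponent $\sigma_2=d^s+\sigma^+$. Note that $\sigma_1+\sigma_2=d$.

Apply Lemma~\ref{l.inter} to $\Phi_{T,t}=g_{\omega,T,t}\circ g_\omega^{-1}$. For almost every small $(\omega,T,t)$, there are $\rho$ and $x\in\supp\beta_\rho^-$ with $\Phi_{T,t}(x)\in\supp\beta^+$. The points $g_\omega^{-k}(x)$, $k\ge2$, and the forward $g_\omega$-orbit of $\Phi_{T,t}(x)$ avoid $V$. Hence, for $g_{\omega,T,t}$, the point $g_\omega^{-1}(x)$ belongs to the unstable set of the continuation of $\Lambda^-$ and to the stable set of the continuation of $\Lambda^+$.

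The maps in $\cU$ without such an intersection form a $G_\delta$ set. Since $g\in\cU$ was arbitrary, this set meets every translate of the probe in a null set. So it is shy. \qed

\section{Proof of Theorem~\ref{t.A}: Sufficiency of the inequality}\label{s.suf}

Fix a countable basis of the space of probabilities on $M$. For each pair $\cV^\pm$ of its elements, consider the diffeomorphisms satisfying the hypotheses of Theorem~\ref{t.cycle}, and cover them by countably many of the neighborhoods $\cU$. We find that almost every $f\in\MB^r(M)$ has the following property.
\begin{enumerate}
\item[$(\ast)$] If $f$ has horseshoes $\Lambda_0^\pm$ as in Theorem~\ref{t.cycle} for basic open sets $\cV^\pm$, then it has horseshoes $\Lambda^\pm$ of the same types, with all their measures in $\cV^\pm$, such that $W^u(\Lambda^-)\cap W^s(\Lambda^+)\ne\emptyset$.
\end{enumerate}

Fix such an $f$, and let $h^0(\mu)\ge\kappa(\mu)$. Assume that $\chi^c(\mu)\le0$, the other case being symmetric. We show that $\mu\in\cP^-$. If $\kappa(\mu)=0$, this is Lemma~\ref{l.onesign}. Otherwise take $\mu'$ from Lemma~\ref{l.dual}. Then $\chi^+(\mu-\mu')=0$. By Lemma~\ref{l.onesign}, it suffices to show that the normalization of $\mu'$ lies in $\cP^-$. So we may assume that
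\[
h(\mu)\ge\chi^+(\mu)=\chi^-(\mu)>0.
\]
The set $\cP^-$ is closed. After mixing $\mu$ with a small amount of the measure in \ref{P4}, we may assume that the first inequality is strict and that the components with zero exponent carry positive entropy.

Divide these components equally between the negative and the positive part of $\mu$. This gives $\mu=\theta\mu^-+(1-\theta)\mu^+$, where $\mu^\pm$ are probabilities of positive entropy with $\chi^\mp(\mu^\pm)=0$, and
\[
\theta|\chi^c(\mu^-)|=(1-\theta)\chi^c(\mu^+)=\kappa(\mu).
\]
Therefore
\[
\frac{h(\mu^-)}{|\chi^c(\mu^-)|}+\frac{h(\mu^+)}{\chi^c(\mu^+)}=\frac{h(\mu)}{\kappa(\mu)}>1.
\]
Fix $\theta'\in(\theta,1)$. Take small basic neighborhoods $\cV^\pm$ of $\mu^\pm$ such that $\varphi^c$ has negative integral for all measures in $\theta'\cV^-+(1-\theta')\cV^+$. By Lemma~\ref{l.onesign}, there are horseshoes $\Lambda_0^\pm$ of positive entropy, with measures in $\cV^\pm$, whose central dimensions have sum larger than one. By $(\ast)$ and Lemma~\ref{l.close}, the set $\cP^-$ meets $\theta'\cV^-+(1-\theta')\cV^+$. Shrinking $\cV^\pm$ and letting $\theta'\to\theta$, we get $\mu\in\cP^-$. This completes the proof of Theorem~\ref{t.A}. \qed

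\section{Proofs of Theorems~\ref{t.B} and~\ref{t.C}}\label{s.BC}

\subsection{Proof of Theorem~\ref{t.B}}
By Theorem~\ref{t.A}, it suffices to show that every $\mu\in\cP^-\cup\cP^+$ with $\chi^c(\mu)=\alpha$ is a limit of ergodic measures with exponent exactly $\alpha$.

For $\alpha=0$ we use \cite[Proposition 3.3 and Section 7]{CD}. It gives $A>0$ such that every hyperbolic periodic measure $\nu$ is within Wasserstein distance $A|\chi^c(\nu)|$ of $\Merg^0(f)$. Apply this to a sequence converging to $\mu$. For the last assertion of the theorem, note that $\chi^c(\mu)=0$ implies $h^0(\mu)=h(\mu)$ and $2\kappa(\mu)=\int|\chi^c(x)|\,d\mu$.

Suppose that $\alpha<0$, so that $\mu\in\cP^-$. By \ref{P3} and \ref{P4}, there are contracting saddles with exponents on both sides of $\alpha$. Since $\cP^-$ is convex, there are two such saddles whose measures are arbitrarily close to $\mu$. They lie in a horseshoe contained in a small neighborhood of a transverse heteroclinic cycle between them. All measures of this horseshoe are close to $\mu$. By \ref{P2}, one of its ergodic measures has exponent $\alpha$. The case $\alpha>0$ is symmetric. \qed

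\subsection{Proof of Theorem~\ref{t.C}}
The measures in (2) have $h^0=0$ and $\kappa>0$, so (2) follows from Theorem~\ref{t.A}.

To prove (1), let $p$ be a contracting and $q$ an expanding saddle of $f\in\MB^r(M)$, with periodic measures $\mu_p$ and $\mu_q$. Let $z_0$ be a transverse homoclinic point of $q$, and let $\widehat\Lambda$ be a horseshoe containing $p$ and $\Gamma$. The points of $W^u(\cO(p))\cap\widehat\Lambda$ are dense in $\widehat\Lambda$. By Lemma~\ref{l.route} and Remark~\ref{r.send}, there are points $x\in W^u(\cO(p))$ arbitrarily close to $z_0$ whose iterates $f^{-k}(x)$, $k\ge2$, avoid a fixed small ball around $f^{-1}(z_0)$. A $C^r$-small perturbation supported in this ball sends $f^{-1}(x)$ to $z_0$. It creates an intersection of $W^u(\cO(p))$ with $W^s(\cO(q))$.

By Lemma~\ref{l.close}, for the perturbed map every measure $\theta\mu_p+(1-\theta)\mu_q$ is a limit of hyperbolic periodic measures. Fix $k\ge1$ and a rational $\theta\in(0,1)$. Having a hyperbolic periodic measure at distance less than $1/k$ from $\theta\mu_p+(1-\theta)\mu_q$ is therefore an open and dense condition, wherever the continuations of $p$ and $q$ are defined. Countably many local continuations account for all saddles. Hence, for generic $f$, all these combinations belong to $\cP^-\cup\cP^+$. By Lemma~\ref{l.onesign}, they are dense in $\Minv(f)$. \qed

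\begin{thebibliography}{99}

\bibitem{ABC} F.~Abdenur, C.~Bonatti, and S.~Crovisier, \emph{Nonuniform hyperbolicity for $C^1$-generic diffeomorphisms}, Israel J. Math. 183 (2011).

\bibitem{Ano} D.~V. Anosov, \emph{Extension of zero-dimensional hyperbolic sets to locally maximal ones}, Sb. Math. 201 (2010).

\bibitem{BBD} J.~Bochi, C.~Bonatti, and L.~J. D\'iaz, \emph{Robust criterion for the existence of nonhyperbolic ergodic measures}, Comm. Math. Phys. 344 (2016).

\bibitem{BD} C.~Bonatti and L.~J. D\'iaz, \emph{Abundance of $C^1$-robust homoclinic tangencies}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem{BDU} C.~Bonatti, L.~J. D\'iaz, and R.~Ures, \emph{Minimality of strong stable and unstable foliations for partially hyperbolic diffeomorphisms}, J. Inst. Math. Jussieu 1 (2002).

\bibitem{BZ} C.~Bonatti and J.~Zhang, \emph{Periodic measures and partially hyperbolic homoclinic classes}, Trans. Amer. Math. Soc. 372 (2019).

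\bibitem{CD} C.~Crispim and L.~J. D\'iaz, \emph{Denseness of zero entropy aperiodic ergodic measures}, arXiv:2603.28398.

\bibitem{DGRZ} L.~J. D\'iaz, K.~Gelfert, M.~Rams, and J.~Zhang, \emph{Full flexibility of entropies among ergodic measures for partially hyperbolic diffeomorphisms}, arXiv:2505.03079.

\bibitem{DGS} L.~J. D\'iaz, K.~Gelfert, and B.~Santiago, \emph{Weak$^\ast$ and entropy approximation of nonhyperbolic measures: a geometrical approach}, Math. Proc. Cambridge Philos. Soc. 169 (2020); arXiv:1804.05913.

\bibitem{EKW} A.~Eizenberg, Y.~Kifer, and B.~Weiss, \emph{Large deviations for $\mathbb Z^d$-actions}, Comm. Math. Phys. 164 (1994).

\bibitem{Gan} S.~Gan, \emph{A generalized shadowing lemma}, Discrete Contin. Dyn. Syst. 8 (2002).

\bibitem{GS} S.~Gan and Y.~Shi, \emph{$C^r$-closing lemma for partially hyperbolic diffeomorphisms with 1D-center bundle}, arXiv:2004.06855.

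\bibitem{Gel} K.~Gelfert, \emph{Horseshoes for diffeomorphisms preserving hyperbolic measures}, Math. Z. 283 (2016).

\bibitem{Gou} N.~Gourmelon, \emph{Adapted metrics for dominated splittings}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem{HT} X.~Hou and X.~Tian, \emph{Analytic paths of ergodic measures with prescribed invariants}, arXiv:2606.22861.

\bibitem{HSY} B.~R. Hunt, T.~Sauer, and J.~A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{Kah} J.-P. Kahane, \emph{Sur la dimension des intersections}, in Aspects of Mathematics and its Applications, North-Holland, 1986.

\bibitem{Mat} P.~Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{MY} C.~G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001).

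\bibitem{PT} J.~Palis and F.~Takens, \emph{Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations}, Cambridge University Press, 1993.

\bibitem{PS} M.~Pollicott and K.~Simon, \emph{The Hausdorff dimension of $\lambda$-expansions with deleted digits}, Trans. Amer. Math. Soc. 347 (1995).

\bibitem{Sig70} K.~Sigmund, \emph{Generic properties of invariant measures for Axiom A diffeomorphisms}, Invent. Math. 11 (1970).

\bibitem{Sig74} K.~Sigmund, \emph{On dynamical systems with the specification property}, Trans. Amer. Math. Soc. 190 (1974).

\bibitem{Sig77} K.~Sigmund, \emph{On the connectedness of ergodic systems}, Manuscripta Math. 22 (1977).

\bibitem{YZ} D.~Yang and J.~Zhang, \emph{Non-hyperbolic ergodic measures and horseshoes in partially hyperbolic homoclinic classes}, J. Inst. Math. Jussieu 19 (2020).

\end{thebibliography}

\end{document}
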